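\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\F{\mathbb F}
\def\PP{\mathbb P}
\def\Sph{\mathbb S}
\def\Om{\Omega}
\def\eps{\varepsilon}
\def\K{\mathcal K}
\def\A{\mathcal A}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Faber-Krahn minimizers in projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the sharp Faber-Krahn inequality in the real, complex and quaternionic projective spaces of every dimension. A geodesic ball is the unique minimizer of the first Dirichlet eigenvalue among sets of its volume, provided that its eigenvalue is at least the first nonzero eigenvalue of the space. When $\F\PP^n$ has diameter $\pi/2$, this allows all radii up to $\arctan\sqrt n$, which in $\C\PP^n$ amounts to more than $1/e$ of the total volume. In particular we find the smallest nodal domain in every eigenspace. The proof uses no sharp isoperimetric inequality, and it covers some balls that are not isoperimetric. We classify the minimizers of an auxiliary free boundary problem by combining a divergence identity with an exact second variation formula, and we conclude by a Riccati comparison.

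\medskip
\noindent{\it Keywords:} Shape optimization, Faber-Krahn inequality, projective spaces, free boundary problems, second variation, nodal domains.
\end{abstract}

\section{Introduction and main results}

Given a Riemannian manifold $(M,g)$ and an open or quasi-open set $\Om\subset M$, let $\lambda_1(\Om)$ be the first Dirichlet eigenvalue of the Laplace-Beltrami operator in $\Om$. A {\it Faber-Krahn minimizer} of volume $m\in(0,\vol(M))$ is a set that achieves
\begin{equation}\label{eq:FK}
FK(m)=\inf\{\lambda_1(\Om)\;;\;\Om\subset M\text{ quasi-open},\ \vol(\Om)=m\}.
\end{equation}
Lamboley and Sicbaldi \cite{LS} showed that if $M$ is compact and connected, then minimizers exist, are open, and have a smooth boundary outside a closed set of codimension at least $5$. As they point out, one can hope to identify the minimizers only when $M$ has symmetries. The first spaces to consider are the two-point homogeneous ones, where every geodesic ball is a critical point of \eqref{eq:FK}.

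The usual route goes through the isoperimetric problem. If the balls of volume at most $m$ are isoperimetric, symmetrization shows that the ball of volume $m$ solves \eqref{eq:FK}. This settles the Euclidean space, the sphere and the real hyperbolic space \cite{Cha}. It also settles the other rank one symmetric spaces of noncompact type, thanks to the recent proof of the Gromov-Ros conjecture by Kalaj \cite{Kal}.

The projective spaces behave differently. According to a conjecture of Burago-Zalgaller \cite{BZ} and Berger \cite{Ber}, their isoperimetric regions are tubes around projective subspaces, whose dimension changes with the volume. The real case is treated by Ritor\'e and Ros \cite{RR} in dimension $3$, and by Viana \cite{Via} in general. For $\C\PP^n$ and $\HH\PP^n$, balls are known to be isoperimetric below a non-explicit volume that depends on $n$, see \cite{Nar}. (A solution of the conjecture is proposed in the preprint \cite{Mem}, but the later paper \cite{Via} still presents it as open.) To our knowledge, the Faber-Krahn inequality in these two families was not known on any range of relative volumes that is independent of $n$.

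\medskip

From now on $M=\F\PP^n$, where $\F\in\{\R,\C,\HH\}$, $d=\dim_\R\F$ and $n\geq2$, with the standard metric of diameter $\pi/2$. The first nonzero eigenvalue of $M$ is
\[
\mu=2d(n+1).
\]
For $o\in M$, the function $\cos^2\mathrm{dist}(o,\cdot)-\frac1{n+1}$ is an eigenfunction for $\mu$. It is positive exactly in the geodesic ball of center $o$ and radius
\[
r_*=\arctan\sqrt n .
\]
This ball has first Dirichlet eigenvalue $\mu$, so it is the analogue of a hemisphere. We call $m_*$ its volume, and we write $B^m$ for a geodesic ball of volume $m$. Our main result is the following.

\begin{theorem}[Faber-Krahn inequality]\label{th:FK}
Let $0<m\leq m_*$, that is, $\lambda_1(B^m)\geq\mu$. Then every quasi-open set $\Om\subset\F\PP^n$ of volume $m$ satisfies
\[
\lambda_1(\Om)\geq\lambda_1(B^m).
\]
Equality holds if and only if $\Om$ is a geodesic ball, up to a set of zero capacity.
\end{theorem}

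In $\C\PP^n$ we have $m_*/\vol(M)=\big(\frac n{n+1}\big)^n>\frac1e$. As $n\to\infty$, this ratio tends to $0.317\ldots$ in $\R\PP^n$, to $e^{-1}=0.367\ldots$ in $\C\PP^n$, and to $3e^{-2}=0.406\ldots$ in $\HH\PP^n$.

A nodal domain of an eigenfunction of $M$ with eigenvalue $\lambda>0$ has first Dirichlet eigenvalue $\lambda\geq\mu$. The range of Theorem \ref{th:FK} is therefore exactly the one needed for the next statement, which follows at once.

\begin{corollary}[Nodal domains]\label{cor:nodal}
Fix a nonzero eigenvalue of $\F\PP^n$. Among all nodal domains of the corresponding eigenfunctions, the central ball of the zonal eigenfunction has the least volume.
\end{corollary}

For the first eigenspace of $\C\PP^n$, the moment map turns this statement into Gr\"unbaum's inequality \cite{Gru} for a simplex.

We deduce Theorem \ref{th:FK} from a sharp inequality of Saint-Venant type for the operator $-\Delta-\mu$. Let
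\[
\K_m=\{f\in H^1(M)\;;\;f\geq0,\ \vol(\{f>0\})\leq m\}.
\]
For $m<m_*$, let $u_m\in H^1_0(B^m)$ solve $-\Delta u_m-\mu u_m=1$ in $B^m$, and set $T(m)=\int u_m$.

\begin{theorem}[Saint-Venant inequality for $-\Delta-\mu$]\label{th:SV}
Let $0<m<m_*$. Every $f\in\K_m$ satisfies
\begin{equation}\label{eq:SV}
\Big(\int_Mf\Big)^2\leq T(m)\int_M\big(|\nabla f|^2-\mu f^2\big).
\end{equation}
Equality holds if and only if $f$ is a multiple of $u_m$, for some geodesic ball of volume $m$.
\end{theorem}

\begin{remark}\label{rk:noniso}
Theorem \ref{th:FK} cannot be obtained by the symmetrization argument recalled above, even from a complete solution of the isoperimetric problem. Compare $B^{m_*}$ with the tube of the same volume around $\F\PP^1$, and divide the perimeters by $\sqrt{d(n+1)}\vol(M)$. As $n\to\infty$, they converge to the Gaussian perimeters of $\{|z|^2>d\}\subset\R^d$ and of the exterior of a centered ball in $\R^{2d}$ with the same Gaussian measure. These limits are approximately $0.4839$ and $0.4808$ for $d=1$, and $0.52026$ and $0.51992$ for $d=2$. So for large $n$ the ball $B^{m_*}$ is not isoperimetric in $\R\PP^n$ or in $\C\PP^n$. (In real projective spaces of low dimension, on the other hand, symmetrization gives a larger range than ours.)
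\end{remark}

\begin{remark}
Some restriction on $m$ is necessary. When $m$ is close to $\vol(M)$, the complement of $B^m$ is a thin tube around $\F\PP^{n-1}$. Its capacity is much larger than that of a ball of the same volume, so the complement of a small ball has a lower eigenvalue than $B^m$. We do not determine the minimizers for $m>m_*$, and we do not claim that $m_*$ is the last volume for which balls are optimal. The Cayley plane is not covered, because we use the Hopf fibration.
\end{remark}

We now describe the proofs and the earlier ideas on which they draw.

\medskip

\noindent{\bf About Theorem \ref{th:SV}.} An optimal function $u$ solves a one-phase free boundary problem, to which the regularity theory of \cite{LS} applies. We choose the operator $-\Delta-\mu$ because all its radial solutions are affine functions of $\cos^2\mathrm{dist}(o,\cdot)$, which makes exact computations possible. Let $\bar h$ be the mean value of the second normal derivative of $u$ on the free boundary. We prove two opposite estimates.
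\begin{itemize}
\item A divergence identity shows that $\bar h$ is at most its value for a ball (Lemma \ref{lem:div}). The argument is in the tradition of the $P$-function of Weinberger \cite{Wei} and of the gradient comparison of Kr\"oger \cite{Kro}. The Bochner formula alone is not sharp when $d>1$. We give different weights to the Hermitian part of the Hessian and to its complement, a device that goes back to Lichnerowicz \cite{Lic} and is also central in the identity of Jerison and Lee \cite{JL}.
\item The second variation gives the reverse estimate (Lemma \ref{lem:test}). The boundary values of our test map are of the type used by do Carmo, Ritor\'e and Ros \cite{CRR} and by Viana \cite{Via} for hypersurfaces of $\R\PP^n$. We find an extension to the domain for which all interior terms combine into one negative square.
\end{itemize}
The two estimates are compatible only for a geodesic ball. No symmetry of $u$ is assumed or proved beforehand.

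\medskip

\noindent{\bf About Theorem \ref{th:FK}.} We apply \eqref{eq:SV} on every superlevel set of the first eigenfunction of a minimizer, and we integrate the resulting inequalities by a Riccati comparison. Passing from torsion to eigenvalue through level sets is reminiscent of the method of Kohler-Jobin \cite{KJ}.

\medskip

\noindent{\bf Description of the paper.} Section \ref{sect:not} collects the geometric facts we need. Section \ref{sect:fb} deals with the regularity and the second variation of the auxiliary problem, and Section \ref{sect:class} classifies its minimizers. Theorems \ref{th:SV} and \ref{th:FK} are proved in Section \ref{sect:proofs}.

\section{Basic notations in projective spaces}\label{sect:not}

We set
\[
N=d(n+1),\qquad s_0=\frac1{n+1}=\frac dN,\qquad\text{so that }\mu=2N.
\]
Elements of $\F^{n+1}$ are columns, scalars act on the right, $a^*$ is the conjugate transpose of $a$, and $\langle a,b\rangle=\mathrm{Re}\,(a^*b)$. We use the same real scalar product on $\F$. The space $M$ is the quotient of the unit sphere $\Sph=\Sph^{N-1}\subset\F^{n+1}$ by the unit scalars. The projection $\Sph\to M$ is a Riemannian submersion whose fibers are totally geodesic and have the same volume. Functions on $M$ are identified with invariant functions on $\Sph$. This identification commutes with $\Delta$, preserves $|\nabla\cdot|$, and multiplies all integrals by one constant.

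The manifold $M$ has dimension $dn$, and $\mathrm{Ric}=(N+2d-4)g$. If $o\in M$ is the class of $e\in\Sph$, we write
\[
s_o(x)=\cos^2\mathrm{dist}(o,x)=|x^*e|^2 .
\]
This function satisfies
\begin{equation}\label{eq:s}
|\nabla s_o|^2=4s_o(1-s_o),\qquad \Delta s_o=2d-2Ns_o .
\end{equation}

Let $J_0=\mathrm{Id}$, and let $J_1,\dots,J_{d-1}$ be the complex structure ($d=2$) or a local standard basis of the quaternionic structure ($d=4$). The {\it $\F$-line} of a nonzero tangent vector $X$ is the span of the vectors $J_aX$. The {\it Hermitian part} of a symmetric $2$-tensor $A$ is
\[
A^+=\frac1d\sum_{a=0}^{d-1}A(J_a\,\cdot\,,J_a\,\cdot\,).
\]
The map $A\mapsto A^+$ is a globally defined, parallel, orthogonal projection, and it fixes $g$. Where $\nabla s_o\neq0$, the Hessian $\nabla^2s_o$ has eigenvalue $2-4s_o$ on the $\F$-line of $\nabla s_o$ and $-2s_o$ on its orthogonal complement. Hence $(\nabla^2s_o)^+=\nabla^2s_o$.

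\begin{lemma}\label{lem:divfree}
Let $v$ solve $\Delta v=2d-2Nv$ in an open subset of $M$, and set $E=(\nabla^2v)^+$ and $D=\nabla^2v-E$. Then
\[
\dv D=0,\qquad \dv E=-(N-2d+4)\nabla v .
\]
\end{lemma}

\begin{proof}
We have $\dv\nabla^2v=\nabla\Delta v+\mathrm{Ric}(\nabla v)=-(N-2d+4)\nabla v$, so it is enough to prove the first identity. Since the projection is parallel, in an orthonormal frame $(e_i)$ we have
\[
(\dv E)(Y)=\frac1d\sum_{a}\sum_i(\nabla_{e_i}\nabla^2v)(J_ae_i,J_aY).
\]
The term $a=0$ was just computed. For $a\geq1$ the tensor $\sum_ie_i\otimes J_ae_i$ is antisymmetric, so the Ricci identity expresses the corresponding term through the curvature tensor and $\nabla v$. At each point $x$ we therefore have $\dv D=C_x(\nabla v)$, for a linear map $C_x$ that does not depend on $v$. For $v=s_o$ we have $D\equiv0$, and the vectors $\nabla s_o(x)$, $o\in M$, span $T_xM$. Hence $C_x=0$.
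\end{proof}

\section{An auxiliary free boundary problem}\label{sect:fb}

For $c\geq0$ and $0<m<\vol(M)$ we consider
\begin{equation}\label{eq:pb}
\min\{J_c(f)\;;\;f\in\K_m\},\qquad J_c(f)=\int_M\big(|\nabla f|^2-\mu f^2-2cf\big).
\end{equation}
In this section and the next one, $u\not\equiv0$ is a solution of \eqref{eq:pb} and $\Om=\{u>0\}$. Existence is discussed in Section \ref{sect:proofs}.

\subsection{Regularity}

\begin{prop}\label{prop:reg}
The function $u$ is Lipschitz continuous on $M$, and $-\Delta u=\mu u+c$ in the open set $\Om$. Moreover $\partial\Om$ is a disjoint union $\Sigma\cup S$, where:
\begin{itemize}
\item $\Sigma$ is a smooth hypersurface of finite positive area, $\Om$ lies locally on one side of $\Sigma$, and $u|_\Om$ is smooth up to $\Sigma$;
\item $|\nabla u|^2=\Lambda$ on $\Sigma$, for a constant $\Lambda>0$;
\item $S$ is compact, is empty if $dn<5$, and has Hausdorff dimension at most $dn-5$ otherwise.
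\end{itemize}
\end{prop}

\begin{proof}
If $c=0$, the minimum in \eqref{eq:pb} is $0$ by homogeneity. Then $FK(m)=\mu$, the set $\Om$ is a Faber-Krahn minimizer, and the statement is \cite[Theorem 1.2 and Sections 4.3, 4.5, 4.11]{LS}. The same proof applies when $c>0$ (see \cite{Bri} for the Euclidean problem with a source term). We redo the steps that involve the volume constraint, and then list the changes in the local theory.

\medskip
\noindent{\bf Step 1: penalization.} As in \cite[Section 4.1]{LS}, we have $\Delta u+\mu u+c\geq0$ on $M$, so $u$ is bounded. The set $\Om$ has neither zero nor full volume, and $M$ minus a point is connected. Hence there are smooth vector fields $X_1,X_2$ with disjoint supports such that $\int_\Om\dv X_i=1$. When $u$ is transported by smooth flows, $J_c(u)$ and $\vol(\Om)$ depend smoothly on the flow times. By the Lagrange multiplier rule, there is $\Lambda\geq0$ such that $J_c(u)+\Lambda\vol(\Om)$ is stationary under every smooth flow.

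Let $f\geq0$ be an $H^1$ function equal to $u$ outside a ball $B_\rho$ of small radius. This ball misses the support of one of the $X_i$. We restore the volume of $\{f>0\}$ with the flow of this field, and minimality gives
\begin{equation}\label{eq:pen}
J_c(u)+\Lambda\vol(\Om)\leq J_c(f)+\Lambda\vol(\{f>0\})+C\big(\vol(\{f>0\})-\vol(\Om)\big)^2 .
\end{equation}
This is the two-sided penalization of \cite[Section 4.4]{LS}.

\medskip
\noindent{\bf Step 2: $\Lambda>0$.} Suppose that $\Lambda=0$, and let $f$ be the harmonic replacement of $u$ in $B_\rho$. Then \eqref{eq:pen} gives $\int|\nabla(u-f)|^2\leq C\int|u-f|+C\rho^{2dn}$. By the Poincar\'e inequality, $\int|\nabla(u-f)|^2\leq C\rho^{dn+2}$. Campanato's criterion yields $u\in C^1(M)$, so $\nabla u=0$ on $\partial\Om$. Since $u$ is superharmonic in $\Om$, this contradicts the Hopf lemma at a boundary point touched by an interior ball.

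\medskip
\noindent{\bf Step 3: local theory.} The remaining arguments of \cite{LS} are local. They rely on \eqref{eq:pen}, on stationarity and on $\Lambda>0$, and the source term enters as follows.
\begin{itemize}
\item In the Lipschitz and density estimates (Sections 4.3 and 4.8), the competitor $f$ solves $-\Delta f=\mu u+c$ in a ball. The identity $J_c(u)-J_c(f)=\int|\nabla(u-f)|^2+\mu\int(u-f)^2$ is unchanged.
\item In the non-degeneracy estimate (Section 4.6), the source of the barrier becomes $\mu\|u\|_{\infty,B_\rho}+c$. This adds $O(\rho)$ to a factor that only has to be less than $1$.
\item In the perimeter estimate (Section 4.7), truncation at height $t$ produces one more term of the admissible size $O(t)$.
\item In the Weiss formula (Section 4.9), the error in the derivative is $O(1)$ instead of $O(\rho)$, and is still integrable.
\item The source disappears in blow-up limits (Section 4.10), which are again homogeneous minimizers of the Alt-Caffarelli functional. The flatness theorem used in Section 4.11, which goes back to \cite{DS}, allows a bounded continuous right-hand side.
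\end{itemize}
This proves the statement. Note that $\Sigma\neq\emptyset$, because $S$ is too small to separate $M$.
\end{proof}

Dividing $u$ and $c$ by $\sqrt\Lambda$, we assume until the end of Section \ref{sect:class} that $\Lambda=1$. On $\Sigma$, the vector $\nu=\nabla u$ is then the {\it inner} unit normal. We set $h=\nabla^2u(\nu,\nu)$. Since $|\nabla u|$ is constant on $\Sigma$,
\begin{equation}\label{eq:h}
\nabla^2u\,(\nu)=h\,\nu\quad\text{on }\Sigma .
\end{equation}

\subsection{Second variation}

The set $S$ has zero capacity. We fix smooth functions $0\leq\eta_j\leq1$ that vanish near $S$, equal $1$ outside the $\frac1j$-neighborhood of $S$, and satisfy $\int|\nabla\eta_j|^2\to0$. Integrals over $\Sigma$ are understood as limits, with the factor $\eta_j$ inserted. With this convention,
\begin{equation}\label{eq:stokes}
\int_\Om\dv Z=-\int_\Sigma\langle Z,\nu\rangle
\end{equation}
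for every vector field $Z$ that is smooth on $\Om\cup\Sigma$, with $Z\in L^2(\Om)$ and $\dv Z\in L^1(\Om)$.

Let $\A$ be the algebra of bounded functions that are smooth on $\Om\cup\Sigma$ and have gradient in $L^2(\Om)$. We define
\[
Q(\phi,\psi)=\int_\Om\big(\langle\nabla\phi,\nabla\psi\rangle-\mu\phi\psi\big)+\int_\Sigma h\,\phi\psi,\qquad Q(\phi)=Q(\phi,\phi).
\]

\begin{prop}\label{prop:stab}
We have $\nabla^2u\in L^2(\Om)$. The form $Q$ is well defined on $\A$, and $Q(\phi)\geq0$ for every $\phi\in\A$ with $\int_\Sigma\phi=0$.
\end{prop}

\begin{proof}
{\bf Step 1: functions vanishing near $S$.} The computation is classical, see for example \cite{CJK}. Let $\phi,\zeta\in\A$ vanish near $S$, with $\int_\Sigma\phi=0$ and $\int_\Sigma\zeta=1$. We extend $u|_\Om$, $\phi$ and $\zeta$ smoothly across $\Sigma$, and we take the positive part of $u+t\phi+\eps\zeta$ as a competitor. Let $\mathcal F(t,\eps)$ be the sum of its energy $J_c$ and of the volume of its positivity set. With $u_t=u+t\phi$,
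\[
\partial_t\mathcal F(t,0)=-2\int_{\{u_t>0\}}\phi\,(\Delta u_t+\mu u_t+c)+\int_{\partial\{u_t>0\}}\phi\,\Big(\frac1{|\nabla u_t|}-|\nabla u_t|\Big).
\]
The same formula holds with $\zeta$ in place of $\phi$, so $(0,0)$ is a critical point of $\mathcal F$. The free boundary moves with velocity $-\phi\nu$, and along this motion $|\nabla u_t|$ has derivative $\partial_\nu\phi-h\phi$ at $t=0$. Therefore
\[
\partial_t^2\mathcal F(0,0)=-2\int_\Om\phi\,(\Delta\phi+\mu\phi)-2\int_\Sigma\phi\,(\partial_\nu\phi-h\phi)=2Q(\phi).
\]
By the implicit function theorem, the volume is constant along a curve $\eps(t)=O(t^2)$. Minimality along this curve gives $Q(\phi)\geq0$.

\medskip
\noindent{\bf Step 2: removal of $S$.} For $\varphi\in\A$ vanishing near $S$, the Bochner formula and \eqref{eq:h} give
\begin{equation}\label{eq:boch}
\int_\Sigma h\varphi=-\int_\Om\Big[\nabla^2u(\nabla u,\nabla\varphi)+\varphi\big(|\nabla^2u|^2-(N-2d+4)|\nabla u|^2\big)\Big].
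\end{equation}
Step 1 applied to $\eta_j-(\int_\Sigma\eta_j)\zeta$ shows that $\int_\Sigma h\eta_j^2$ is bounded from below. Taking $\varphi=\eta_j^2$ in \eqref{eq:boch} and using that $u$ is Lipschitz, we obtain
\[
\int_\Om\eta_j^2|\nabla^2u|^2\leq C+C\int_\Om\eta_j|\nabla\eta_j||\nabla^2u| .
\]
Hence $\nabla^2u\in L^2(\Om)$. It follows that for every $\varphi\in\A$, both $\int_\Sigma h\eta_j\varphi$ and $\int_\Sigma h\eta_j^2\varphi$ converge to the right-hand side of \eqref{eq:boch}. So $Q$ is well defined on $\A$. If $\phi\in\A$ and $\int_\Sigma\phi=0$, we apply Step 1 to $\eta_j\phi-(\int_\Sigma\eta_j\phi)\zeta$ and let $j\to\infty$.
\end{proof}

Since $\nabla u\in L^\infty$ and $\nabla^2u\in L^2$, all the integrations by parts in the next section are justified by \eqref{eq:stokes}, on $M$ or on $\Sph$.

\section{Classification of the minimizers}\label{sect:class}

\begin{prop}\label{prop:ball}
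Every solution $u\not\equiv0$ of \eqref{eq:pb} is a multiple of $(s_o-\cos^2r)^+$, for some $o\in M$ and $r\in(0,r_*]$. Moreover $r=r_*$ if and only if $c=0$.
\end{prop}

We multiply the volume and area measures by the same constant, so that $\Sigma$ has area $1$. We set
\[
V=\int_\Om1,\qquad\bar h=\int_\Sigma h,\qquad \tau=\frac cN\geq0,
\]
so that $-\Delta u=2Nu+N\tau$ in $\Om$. The function $r\mapsto(1-s_0)\cot r-s_0\tan r$ decreases from $+\infty$ to $0$ on $(0,r_*]$. Let $r$ be the radius at which it equals $\tau$, and let $b_0=\sin r\cos r$. Then
\begin{equation}\label{eq:r}
s_0+\tau b_0=\cos^2r,\qquad \tan r-\cot r+2\tau=\frac{1-2s_0}{b_0}.
\end{equation}

\subsection{A divergence identity}

We compare the function
\[
v=\cos^2r+2b_0u
\]
with $s_o$. By \eqref{eq:r}, it satisfies $\Delta v=2d-2Nv$ and $v\geq\cos^2r\geq s_0$ in $\Om$. In view of \eqref{eq:s} we introduce
\[
P=|\nabla v|^2-4v(1-v),
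\]
which vanishes on $\Sigma$.

\begin{lemma}\label{lem:div}
We have $\bar h\leq\tan r-\cot r$.
\end{lemma}

\begin{proof}
With $E$ and $D$ as in Lemma \ref{lem:divfree}, let
\[
K=E+2vg,\qquad X=K\nabla v-2(1-v)\nabla v,\qquad Y=D\nabla v .
\]
Then $\tr K=2d(1-v)$, $\dv K=-(N-2d+2)\nabla v$, and
\begin{equation}\label{eq:XY}
\nabla P=2(X+Y),\qquad\dv Y=|D|^2 .
\end{equation}

\noindent{\bf Step 1: the divergence of $X$.} At a given point, write $\nabla v=|\nabla v|\,\omega$ with $|\omega|=1$, and set $z=K(\omega,\omega)-2(1-v)$. Thus $\langle X,\nabla v\rangle=z|\nabla v|^2$. Since $K=K^+$, the trace of $K$ on the $\F$-line of $\omega$ is $d(2(1-v)+z)$. Its trace on the orthogonal complement, which has dimension $d(n-1)$, is then $-dz$. By the Cauchy-Schwarz inequality,
\[
|K|^2\geq d\big(2(1-v)+z\big)^2+\frac d{n-1}z^2 .
\]
Using $\langle K,D\rangle=0$ and $N-2d=d(n-1)$, we get
\begin{align*}
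\dv X&=|K|^2-4dv(1-v)-d(n-1)|\nabla v|^2-2(1-v)(2d-2Nv)\\
&\geq\frac{dn}{n-1}z^2+4d(1-v)z-d(n-1)P .
\end{align*}
Now $4(1-v)z=\big(\langle X,\nabla v\rangle-Pz\big)/v$. Substituting this, and then minimizing in $z$, we find
\begin{equation}\label{eq:divX}
v^d\dv(v^{-d}X)\geq\frac{dn}{n-1}z^2-\frac{dPz}v-d(n-1)P\geq-d(n-1)\Big(P+\frac{P^2}{4nv^2}\Big).
\end{equation}

\noindent{\bf Step 2: the weights.} Let $\ell(v)=v+\frac1{n-1}$. Let $\chi(v)$ be the primitive of $v^{-d}$ that equals $\ell(v)v^{-d}$ at $v=\cos^2r$. In particular $\chi>0$ in $\Om$. We consider the vector field
\[
Z=\ell\,v^{-d}X+\chi\,Y-\tfrac12P\,v^{-d}\nabla v .
\]
In $\dv Z$, the derivatives of $\ell$, $\chi$ and $P$ contribute $v^{-d}\langle X+Y-\frac12\nabla P,\nabla v\rangle$, which is zero by \eqref{eq:XY}. Moreover
\[
v^d\dv(v^{-d}\nabla v)=2d-2Nv-4d(1-v)-\frac{dP}v=-2d(n-1)\ell-\frac{dP}v .
\]
When we combine this with \eqref{eq:XY} and \eqref{eq:divX}, the terms linear in $P$ cancel, and we obtain
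\[
\dv Z\geq\chi|D|^2+\frac{d\,P^2}{v^d}\Big(\frac1{2v}-\frac{(n-1)\ell}{4nv^2}\Big)=\chi|D|^2+\frac{d\,\big((n+1)v-1\big)}{4n\,v^{d+2}}\,P^2 .
\]
The right-hand side is nonnegative because $v\geq s_0$. Hence $\int_\Sigma\langle Z,\nu\rangle\leq0$.

On $\Sigma$, the weight $\chi$ is a positive constant and $Z=\chi\,(X+Y)=\frac\chi2\nabla P$. There we also have
\[
\partial_\nu P=4b_0\big(2b_0h-2+4\cos^2r\big)=8b_0^2\,(h-\tan r+\cot r),
\]
and the lemma follows.
\end{proof}

\subsection{A test map}

We lift $u$, $\Om$, $\Sigma$, $\nu$ and $h$ to $\Sph$ without changing their names, and we keep the normalization $\int_\Sigma1=1$. The invariance of $u$ gives $x^*\nabla u=0$. On $\Sigma$, the vectors $x$ and $\nu$ are therefore orthonormal over $\F$.

Consider the matrix
\[
\mathcal B=\int_\Sigma x\,\nu^* .
\]
If $L$ is skew-Hermitian, then $x\mapsto Lx$ is a Killing field of $\Sph$, so $\int_\Sigma\langle Lx,\nu\rangle=0$. This shows that $\mathcal B$ is Hermitian. Its trace is $\int_\Sigma\langle x,\nu\rangle=0$, so its largest eigenvalue $b$ is nonnegative. Let $e$ be a corresponding unit eigenvector. We define
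\[
G=\nabla u+2ux\in\F^{n+1},\qquad\xi=x^*e\in\F,\qquad\beta=G^*e\in\F .
\]
The $2$-homogeneous extension of $u+\tau/2$ is harmonic in the cone over $\Om$, and its gradient on $\Sph$ is $G+\tau x$. Consequently
\begin{equation}\label{eq:int}
\Delta\xi=-(N-1)\xi,\qquad\Delta\beta=-(N-1)\beta\qquad\text{in }\Om .
\end{equation}
On $\Sigma$ we have $G=\nu$ and, by \eqref{eq:h}, $\partial_\nu G=(h\nu-x)+2x$. Hence
\begin{equation}\label{eq:bdry}
\partial_\nu\xi=\beta,\qquad\partial_\nu\beta=h\beta+\xi,\qquad|\xi|^2+|\beta|^2\leq1\qquad\text{on }\Sigma,
\end{equation}
where the last relation is Bessel's inequality. We set $\phi=\langle\xi,\beta\rangle=\langle x\beta,e\rangle$ and
\[
\sigma=\int_\Sigma|\xi|^2,\qquad\gamma=\int_\Sigma|\beta|^2 .
\]
By the choice of $e$, we have $\int_\Sigma x\beta=\mathcal Be=be$, and so $\int_\Sigma\phi=b$.

For a unit scalar $\theta$ we have $G(x\theta)=G(x)\theta$, so $\beta(x\theta)=\bar\theta\beta(x)$. The map $x\beta$ is therefore invariant, and its real components belong to $\A$. For maps of this kind, $Q$ denotes the sum over the real components.

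\begin{lemma}\label{lem:id}
The following identities hold:
\begin{gather}
N\int_\Om|\xi|^2=d\,V+b,\qquad 2N\int_\Om u=1-N\tau V,\qquad\sigma=s_0+\tau b,\label{eq:id1}\\
\int_\Sigma h\phi=\gamma-\sigma,\qquad Q(x\beta)=-2d\int_\Om|\beta|^2-b .\label{eq:id2}
\end{gather}
\end{lemma}

\begin{proof}
The first two identities come from integrating $\Delta|\xi|^2=2d-2N|\xi|^2$ and $\Delta u=-2Nu-N\tau$, with $\partial_\nu|\xi|^2=2\phi$ and $\partial_\nu u=1$. Green's formula for $u$ and $|\xi|^2-s_0$ gives $\sigma-s_0=N\tau\int_\Om(|\xi|^2-s_0)=\tau b$. Green's formula for $\xi$ and $\beta$ gives $\int_\Sigma\langle\xi,\partial_\nu\beta\rangle=\int_\Sigma\langle\beta,\partial_\nu\xi\rangle$, which by \eqref{eq:bdry} is the fourth identity.

For the last one, let $(e_i)$ be an orthonormal basis of $T_x\Sph$ that contains the $d-1$ vectors $x\iota$, where $\iota$ runs over the imaginary units of $\F$. Then
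\[
|\nabla(x\beta)|^2=|\nabla\beta|^2+(N-1)|\beta|^2+2\sum_i\langle e_i\beta,x\,\partial_{e_i}\beta\rangle .
\]
The terms with $x^*e_i=0$ vanish. For $e_i=x\iota$ we have $\partial_{e_i}\beta=-\iota\beta$, so the sum equals $-(d-1)|\beta|^2$. On the other hand, \eqref{eq:int} and \eqref{eq:bdry} give
\[
\int_\Om|\nabla\beta|^2=(N-1)\int_\Om|\beta|^2-\int_\Sigma h|\beta|^2-b .
\]
Inserting these two formulas in the definition of $Q$, with $\mu=2N$, we obtain the result.
\end{proof}

Since $\sigma\geq s_0>0$, we can set $k=b/\sigma$. Our test map is
\[
\Phi=x\beta-\psi\,e,\qquad\text{where }\psi=b\,(1+2ku).
\]
It satisfies $\int_\Sigma\Phi=0$, so $Q(\Phi)\geq0$ by Proposition \ref{prop:stab}.

\begin{lemma}\label{lem:test}
We have
\begin{equation}\label{eq:test}
Q(\Phi)=b\,\big(b\bar h+2\sigma-1\big)-2d\int_\Om|\beta-k\xi|^2-2b\int_\Sigma|\beta-k\xi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
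For $\varphi\in\A$, the definition of $Q$ and the equation of $u$ give
\[
Q(\varphi,1)=-2N\int_\Om\varphi+\int_\Sigma h\varphi,\qquad Q(\varphi,u)=N\tau\int_\Om\varphi-\int_\Sigma\varphi .
\]
By \eqref{eq:id1} we have $1-k\tau=s_0/\sigma$, that is $Nb(1-k\tau)=dk$. Hence
\[
Q(\varphi,\psi)=-2dk\int_\Om\varphi+b\int_\Sigma h\varphi-2bk\int_\Sigma\varphi .
\]
Using \eqref{eq:id1} again,
\[
\int_\Om\psi=bV+\frac{bk}N(1-N\tau V)=\frac kN(d\,V+b)=k\int_\Om|\xi|^2 .
\]
Taking $\varphi=\phi$ and $\varphi=\psi$, we find
\begin{align*}
Q(\phi,\psi)&=-2dk\int_\Om\phi+b(\gamma-\sigma)-2b^2k,\\
Q(\psi)&=-2dk^2\int_\Om|\xi|^2+b^2\bar h-2b^2k .
\end{align*}
Together with \eqref{eq:id2}, this yields
\begin{align*}
Q(\Phi)&=Q(x\beta)-2Q(\phi,\psi)+Q(\psi)\\
&=-2d\int_\Om|\beta-k\xi|^2+b\,(b\bar h+2\sigma-1)-2b\,(\gamma-bk).
\end{align*}
Finally $\int_\Sigma|\beta-k\xi|^2=\gamma-2kb+k^2\sigma=\gamma-bk$.
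\end{proof}

\subsection{Proof of Proposition \ref{prop:ball}}

Suppose first that $b=0$. Then $\mathcal B=0$, every unit vector $e$ is an admissible choice, and \eqref{eq:test} gives $G^*e\equiv0$ for all $e$. This is impossible, since $G=\nu$ on $\Sigma$. Hence $b>0$.

From $Q(\Phi)\geq0$, Lemma \ref{lem:div}, \eqref{eq:id1} and \eqref{eq:r} we obtain
\begin{equation}\label{eq:chain}
0\leq b\bar h+2\sigma-1\leq b\,(\tan r-\cot r+2\tau)-(1-2s_0)=(1-2s_0)\Big(\frac b{b_0}-1\Big).
\end{equation}
As $n\geq2$, we have $1-2s_0>0$, and therefore $b\geq b_0$.

In the other direction, the Cauchy-Schwarz inequality and \eqref{eq:bdry} give
\begin{equation}\label{eq:gram}
b^2\leq\sigma\gamma\leq\sigma(1-\sigma)=(s_0+\tau b)(1-s_0-\tau b).
\end{equation}
The polynomial $t\mapsto(s_0+\tau t)(1-s_0-\tau t)-t^2$ is concave, is positive at $0$, and vanishes at $b_0$ by \eqref{eq:r}. It is thus negative for $t>b_0$, so $b\leq b_0$.

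We conclude that $b=b_0$, that $\sigma=\cos^2r$ and $k=\tan r$, and that equality holds throughout \eqref{eq:chain} and \eqref{eq:gram}. By \eqref{eq:test} we get $\beta=k\xi$, and by \eqref{eq:gram} we get $|\xi|^2+|\beta|^2=1$ on $\Sigma$. If $o$ is the class of $e$, this means that
\[
s_o=|\xi|^2=\cos^2r,\qquad\partial_\nu s_o=2k|\xi|^2=2b_0\qquad\text{on }\Sigma .
\]

Back in $M$, let $B$ be the ball of center $o$ and radius $r$. We have shown that $\Sigma\subset\partial B$ and that $\nu$ points into $B$. The sets $B\setminus S$ and $M\setminus(\overline B\cup S)$ are connected and do not meet $\partial\Om$. So the first is contained in $\Om$, and the second is disjoint from $\Om$. The functions $v$ and $s_o$ solve the same linear equation in $B\setminus S$ and have the same Cauchy data on $\Sigma$. They coincide by Holmgren's theorem and analyticity. By continuity, $u=(s_o-\cos^2r)^+/(2b_0)$ on $M$. Finally, the definition of $r$ shows that $r=r_*$ exactly when $\tau=0$.\qed

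\section{Proofs of the main results}\label{sect:proofs}

We return to the Riemannian volume of $M$. If $B^m$ has center $o$ and radius $r<r_*$, then \eqref{eq:s} gives
\begin{equation}\label{eq:um}
u_m=\frac{(s_o-\cos^2r)^+}{\mu(\cos^2r-s_0)},\qquad m+\mu T(m)=\frac1{\cos^2r-s_0}\int_{B^m}(s_o-s_0).
\end{equation}
The function $u_m$ is the unique minimizer of $J_1$ in $H^1_0(B^m)$, and $J_1(u_m)=-T(m)$. In particular $T$ is strictly increasing on $(0,m_*)$.

\subsection{Proof of Theorem \ref{th:SV}}

Let $m_c$ be the infimum of the numbers $m$ such that $\K_m$ contains some $\varphi\not\equiv0$ with $J_0(\varphi)\leq0$. The function $(s_o-s_0)^+$ shows that $m_c\leq m_*$. By the compactness of the embedding $H^1(M)\subset L^2(M)$, the infimum is attained, and so $m_c>0$.

\medskip
\noindent{\bf Step 1: the theorem holds for $m<m_c$.} The Rayleigh quotient attains its minimum on $\K_m\setminus\{0\}$, and this minimum is larger than $\mu$. Hence $J_1$ is coercive on the weakly closed set $\K_m$, and it has a minimizer, which is nonzero because $\min J_1<0$. By Proposition \ref{prop:ball} and the equation it satisfies, any minimizer is a function $u_{m'}$ with $m'\leq m$. As $T$ is strictly increasing, $m'=m$.

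For $f\in\K_m\setminus\{0\}$ we therefore have
\[
-T(m)\leq\min_{t>0}J_1(tf)=-\frac{(\int f)^2}{J_0(f)},
\]
with equality if and only if a multiple of $f$ is a function $u_m$. This is \eqref{eq:SV} together with its equality case.

\medskip
\noindent{\bf Step 2: $m_c=m_*$.} Let $\varphi\in\K_{m_c}\setminus\{0\}$ and $\eps>0$. The set $\{0<\varphi\leq\eps\}$ has positive volume. Otherwise $\min(\varphi,\eps)/\eps$ would be a nonconstant characteristic function in $H^1(M)$, which is impossible since $M$ is connected. So $(\varphi-\eps)^+$ belongs to $\K_m$ for some $m<m_c$. Letting $\eps\to0$, we see that
\begin{equation}\label{eq:J0}
J_0\geq0\quad\text{on }\K_{m_c}.
\end{equation}
If we had $m_c<m_*$, then Step 1 and the same limit would give $(\int\varphi)^2\leq T(m_c)J_0(\varphi)$. This contradicts the fact that the infimum defining $m_c$ is attained.\qed

\subsection{Proof of Theorem \ref{th:FK}}

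Let $\Om$ be any Faber-Krahn minimizer of volume $m\leq m_*$, let $u\geq0$ be its first eigenfunction, and let $\lambda=\lambda_1(\Om)\leq\lambda_1(B^m)$. By \cite[Theorems 1.1 and 1.2, Proposition 3.2 and Section 4.3]{LS}, such a minimizer exists, $u$ is Lipschitz continuous, and $\Om=\{u>0\}$ up to a set of zero capacity. It is enough to prove that $\{u>0\}$ is a geodesic ball.

If $m=m_*$, then $J_0(u)\leq0$. By \eqref{eq:J0}, the function $u$ solves \eqref{eq:pb} with $c=0$, and Proposition \ref{prop:ball} concludes. From now on $m<m_*$, so that $\lambda>\mu$.

\medskip
\noindent{\bf Step 1: reduction to one variable.} Let $u^*:[0,m]\to[0,\max u]$ be the decreasing rearrangement of $u$. The positive level sets of $u$ are negligible because $\Delta u\neq0$ on them, so $u^*$ is a decreasing homeomorphism. It is locally Lipschitz on $(0,m]$, by the co-area formula and the positivity of the isoperimetric profile of $M$. We set
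\[
q(a)=\int_0^au^*,\qquad\rho=-\frac{(u^*)'}{\lambda q}\geq0,\qquad\text{so that}\quad q''=-\lambda\rho q,\quad q'(m)=0 .
\]
If $t=u^*(a)>0$ is a regular value of $u$, the divergence theorem gives
\begin{equation}\label{eq:flux}
\int_{\{u=t\}}|\nabla u|=\lambda q(a).
\end{equation}
Since $q(a)/a$ is bounded from below, $\int_0^ma\rho(a)\,da$ is finite. Hence the problem
\[
p''=-\mu\rho p,\qquad p(0)=0,\qquad p'(0)=1
\]
has a solution $p\in C^1([0,m])$. From $(p'q-pq')'=(\lambda-\mu)\rho pq$ we see that $p/q$ is positive and nondecreasing. In particular
\begin{equation}\label{eq:sturm}
\frac{p'}p\geq\frac{q'}q\quad\text{on }(0,m].
\end{equation}

We do the same for concentric balls. Let $\varphi_\lambda$ be the radial solution of $\Delta\varphi_\lambda+\lambda\varphi_\lambda=0$ with $\varphi_\lambda(o)=1$. It is positive in $B^m$, because $\lambda\leq\lambda_1(B^m)$. The functions
\[
\hat q(a)=\int_{B^a}\varphi_\lambda,\qquad\hat p(a)=\int_{B^a}(s_o-s_0)
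\]
solve $\hat q''=-\lambda\hat\rho\hat q$ and $\hat p''=-\mu\hat\rho\hat p$, where $\hat\rho(a)=\mathrm{Area}(\partial B^a)^{-2}$. They satisfy the analogue of \eqref{eq:sturm}, and $\hat q'(m)\geq0$. By \eqref{eq:um},
\begin{equation}\label{eq:phat}
\frac{\hat p(a)}{\hat p'(a)}=a+\mu T(a).
\end{equation}

\noindent{\bf Step 2: use of Theorem \ref{th:SV}.} Fix $a\in(0,m]$. Let $F$ be the Lipschitz function that vanishes on $[0,u^*(a)]$ and satisfies $F'\circ u^*=\mu p/(\lambda q)$ on $(0,a)$. Then $(F\circ u^*)'=p''$, so $F\circ u^*=p'-p'(a)$ on $[0,a]$. The function $f=F(u)$ belongs to $\K_a$, and $\{f>0\}=\{u>u^*(a)\}$. By equimeasurability,
\[
\int f=p(a)-ap'(a),\qquad\int f^2=\int_0^ap'^2-2p(a)p'(a)+ap'(a)^2 .
\]
By the co-area formula and \eqref{eq:flux},
\[
\int|\nabla f|^2=\mu^2\int_0^a\rho p^2=\mu\int_0^ap'^2-\mu p(a)p'(a).
\]
Hence $J_0(f)=\mu p'(a)\int f$, and \eqref{eq:SV} becomes $p(a)\leq(a+\mu T(a))\,p'(a)$. In view of \eqref{eq:phat}, we have proved that
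\[
w_\mu:=\frac1\mu\Big(\frac{p'}p-\frac{\hat p'}{\hat p}\Big)\geq0\quad\text{on }(0,m].
\]
Moreover, if $w_\mu(m)=0$, then the equality case of Theorem \ref{th:SV} shows that $\{u>0\}$ is a geodesic ball.

\medskip
\noindent{\bf Step 3: Riccati comparison.} Let $w_\lambda=\frac1\lambda\big(\frac{q'}q-\frac{\hat q'}{\hat q}\big)$. The four differential equations give
\[
w_\lambda'=\hat\rho-\rho-\Big(\frac{q'}q+\frac{\hat q'}{\hat q}\Big)w_\lambda,\qquad w_\mu'=\hat\rho-\rho-\Big(\frac{p'}p+\frac{\hat p'}{\hat p}\Big)w_\mu .
\]
The term $\hat\rho-\rho$ has no sign, since balls need not be isoperimetric, but it disappears in the difference:
\[
\big(q\hat q\,(w_\lambda-w_\mu)\big)'=q\hat q\,\Big(\frac{p'}p-\frac{q'}q+\frac{\hat p'}{\hat p}-\frac{\hat q'}{\hat q}\Big)w_\mu\geq0 .
\]
The sign comes from \eqref{eq:sturm}, its analogue for balls, and Step 2. As $a\to0$ we have $q\hat q=O(a^2)$ and $w_\lambda,w_\mu=O(1/a)$. Hence $w_\lambda\geq w_\mu$ on $(0,m]$. At $a=m$ this gives
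\[
0\leq w_\mu(m)\leq w_\lambda(m)=-\frac{\hat q'(m)}{\lambda\hat q(m)}\leq0 .
\]
So $w_\mu(m)=0$, and $\{u>0\}$ is a geodesic ball.\qed

\end{document}
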